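\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\interior}{\mathrm{int}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PSD}[1]{\mathcal{S}^{#1}_+}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\title{Semidefinite feasibility is not polynomial in the\\ real number model unless factoring is easy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
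The extension of Chubanov's algorithm to symmetric cones has a cost that depends on a tolerance $\epsilon$, and so does every other known efficient method for these cones. It is a long-standing question whether semidefinite feasibility can be decided with a number of arithmetic operations and comparisons that is polynomial in the dimensions alone. We show that it cannot, unless products of two random primes can be factored by Boolean circuits of polynomial size. The same holds for second order cone feasibility, and for the powers of every non-polyhedral regular cone defined by polynomial inequalities with rational coefficients. The lower bound allows real machine constants, randomization, guessing of bits, and unit-cost approximation of square roots and eigenvalues to any positive accuracy. It does not allow exact irrational operations. We also prove a quantitative version, in which the cost must grow at least like $\log\log(1/\epsilon)$. An appendix restates the result for the usual forms of semidefinite programming.
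\end{abstract}

\section{Introduction}\label{sec:int}
We study the homogeneous conic system
\begin{align}
\mathrm{find} & \quad x \tag{P}\label{eq:P}\\
\text{subject to} & \quad \cA x=0,\quad x\in\interior\cK, \notag
\end{align}
where $\cA$ is a matrix and $\cK$ is a \emph{regular} cone, that is, a closed convex cone with nonempty interior that contains no line. The main examples are the symmetric cones. They include the nonnegative orthant, products of Lorentz cones and the positive semidefinite cone $\PSD{n}$.

For the orthant, Chubanov \cite{Ch15} solved \eqref{eq:P} in polynomial time by alternating projections and rescalings. His method was carried over to second order cones by Kitahara and Tsuchiya \cite{KT18}, and to all symmetric cones by Pe\~na and Soheili \cite{PS17} and by Louren\c{c}o, Kitahara, Muramatsu and Tsuchiya \cite{LKMT19}. Following \cite{LKMT19}, call a solution of \eqref{eq:P} \emph{$\epsilon$-feasible} if each of its simple blocks has trace at most $1$ and all of its eigenvalues are at least $\epsilon$. For a cone of rank $r$, the algorithm of \cite{LKMT19} stops after $O(r\log(1/\epsilon))$ rescalings. It then has a solution, a certificate of infeasibility, or the knowledge that no $\epsilon$-feasible solution exists. The third outcome leaves \eqref{eq:P} undecided. Interior point methods, including the recent ones \cite{SZ26}, also depend on a tolerance.

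The question behind this line of work is whether the tolerance can be removed. Can \eqref{eq:P} be decided with a number of arithmetic operations and comparisons that is polynomial in the dimensions alone? For the orthant this is the subject of Smale's ninth problem \cite{Sm98}, and strongly polynomial algorithms for linear programming have recently been found, see \cite{SP26}. For semidefinite programming, Ramana \cite{Ra97} proved that feasibility lies in $\mathrm{NP}_\RR\cap\mathrm{coNP}_\RR$ in the real number model of Blum, Shub and Smale \cite{BSS89}. It is therefore not expected to be $\mathrm{NP}_\RR$-complete. The general upper bound of Porkolab and Khachiyan \cite{PK97} is exponential. As far as we know, membership in $\mathrm{P}_\RR$ has remained open, and no superpolynomial lower bound has been derived from a standard assumption.

We give a negative answer under the assumption that factoring is hard. Let $\Phi(k)$ be the least size of a Boolean circuit that, for some $j\geq k$, factors the product of two independent uniformly random primes not exceeding $2^j$ with probability at least $1/3$. The \emph{factoring hypothesis} states that $\Phi$ grows faster than every polynomial. Our results are the following.
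\begin{enumerate}
\item Let $\cK$ be a symmetric cone of rank $r$ with $\ell$ simple factors. Deciding \eqref{eq:P} takes at least $\Phi(\Omega(r-\ell))^{\Omega(1)}-O(r-\ell)$ operations, even for rational data (Theorem~\ref{theo:main}). Under the factoring hypothesis, \emph{neither second order cone feasibility nor semidefinite feasibility is in $\mathrm{P}_\RR$}. This conclusion also follows from the $\tau$-conjecture of Shub and Smale, which is Smale's fourth problem.
\item An analogous bound holds for $\cK=\cK_0^n$, where $\cK_0$ is \emph{any} non-polyhedral regular cone that is semialgebraic over $\QQ$. It does not matter whether $\cK_0$ is self-dual or homogeneous.
\item For a product of $n$ three-dimensional Lorentz cones, recognizing the instances that have an $\epsilon$-feasible solution takes $\Omega(\min\{\log\log(1/\epsilon),\Phi(n-2)^{1/9}\})-n$ operations (Theorem~\ref{theo:eps}).
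\item A polynomial algorithm for second order cone feasibility would also give small circuits for a nonzero multiple of the multivariate resultant. These circuits would refute almost all overdetermined quadratic systems over large prime fields (Theorem~\ref{theo:res}). This is evidence of hardness that does not involve factoring.
\end{enumerate}
An unconditional superpolynomial bound would prove $\mathrm{P}_\RR\neq\mathrm{NP}_\RR$, so some hypothesis is to be expected.

The idea is simple. There is an instance of \eqref{eq:P} that is feasible exactly when $|b|<\sqrt{a_1}+\dots+\sqrt{a_n}$. An algorithm that separates the feasible instances from the infeasible ones has to test a nonzero polynomial $G(a,b)$ that vanishes on the boundary $b=\sum_i\sqrt{a_i}$. A polynomial cannot tell one square root from the other, so $G$ vanishes on all $2^n$ sheets $b=\sum_i\pm\sqrt{a_i}$. Only one of these sheets is relevant to the convex problem, but together they cover almost all residues modulo any prime well below $2^n$. A product of a few values of $G$ is then a cheaply computable integer divisible by all those primes, and such an integer can be used to factor.

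We now relate this to earlier work and say which ingredients are borrowed.
\begin{enumerate}
\item Goemans \cite{Go97} observed that comparing sums of square roots reduces to semidefinite programming. Tarasov and Vyalyi \cite{TV08} did the same for comparing numbers given by arithmetic circuits, see also \cite{ABKM09}. These are obstacles in the Turing model, and they disappear when arithmetic has unit cost. Indeed, Tiwari \cite{Ti92} compares sums of square roots of integers with a number of operations polynomial in the \emph{bit length}. We show that the dependence on the bit length is necessary.
\item The algebraic degree of semidefinite programming is exponential \cite{NRS10}. One multiplication can double the degree, so this fact alone gives only polynomial lower bounds.
\item Extracting a polynomial from the path of a generic input, and eliminating machine constants, are standard techniques \cite{BCSS98,Bu04}. Shub and Smale \cite{SS95} used them to relate $\mathrm{P}_\CC\neq\mathrm{NP}_\CC$ to the cost of computing multiples of factorials. Their problem is to decide whether $x\in\{1,\dots,k\}$, and over $\RR$ it is solved by binary search. In our problem comparisons do not help, because the exponentially many sheets form a single irreducible hypersurface.
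\item The passage from such multiples, or from polynomials with many integer roots, to factoring goes back to Shamir \cite{Sh79} and Lipton \cite{Li94}. Lemma~\ref{lemma:factor} is a version of their idea, and we include its proof.
\end{enumerate}

Section~\ref{sec:pre} fixes the model and recalls the link with factoring. Section~\ref{sec:bd} extracts a polynomial from an algorithm and converts it into an integer with many prime divisors. Section~\ref{sec:full} contains the main theorem, and Section~\ref{sec:more} contains the two complements. Section~\ref{sec:conc} discusses what is not covered. Appendix~\ref{app:sdp} treats the usual forms of semidefinite programming.

\section{Preliminary considerations}\label{sec:pre}

\subsection{The model of computation}\label{sec:model}
Fix a finite set $\mathcal{C}\subset\RR$ of machine constants that contains $0$ and $1$. A \emph{computation tree} starts from the input numbers and the elements of $\mathcal{C}$. Each internal node does one of the following.
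\begin{enumerate}[label=({\it\roman*})]
\item It adds, subtracts, multiplies or divides two available numbers. We assume that a division is preceded by a test showing that the divisor is nonzero.
\item It branches on the sign of an available number, which may be positive, zero or negative.
\item It calls an \emph{inexact oracle}. Such an oracle is an open set $O\subseteq\RR^j\times\RR^{j'}$ whose projection to $\RR^j$ is onto. Given a vector $z$ of available numbers, it returns an arbitrary $w$ with $(z,w)\in O$. The call counts as $j'$ steps.
\end{enumerate}
The leaves carry labels, and the \emph{depth} is the largest number of steps on a path.

Inexact oracles make the lower bound stronger. For any continuous function $f$, the condition $\|w-f(z)\|<1/(1+\zeta^2)$ defines such an oracle, where $\zeta$ is one more number chosen by the algorithm. So square roots, exponentials and eigenvalues can be approximated to any positive accuracy at unit cost. An approximate eigendecomposition is also of this type.

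\begin{definition}\label{def:alg}
An \emph{algorithm of cost $T$} is a finite family of computation trees of depth at most $T$, together with a rule that determines the answer from the labels they reach. It is correct on an input if the answer is right for all admissible replies of the oracles.
\end{definition}

On inputs of a fixed size, a Blum--Shub--Smale machine that runs for $T$ steps unfolds into a single tree of depth $O(T)$. A machine that tosses coins or guesses bits gives one tree for each bit string, and the rule is a majority or a disjunction. We do not require the trees for different sizes to be related, except that $\mathcal{C}$ is fixed. We require correctness only on rational inputs. If the running time is bounded only on rational inputs, we cut the trees at that depth and label the new leaves arbitrarily.

\subsection{Straight-line programs and factoring}
For a polynomial $G$ with integer coefficients, $\tau(G)$ is the least number of additions, subtractions and multiplications needed to obtain $G$ from the variables and the constant $1$. Integers are included as a special case, and $\tau(m)=O(\log m)$ for $m\geq2$. By induction, $G$ has degree at most $2^{\tau(G)}$, and the absolute values of its coefficients sum to at most $2^{2^{\tau(G)}}$. The $\tau$-conjecture \cite{SS95,Sm98} states that a nonzero $G$ in one variable has at most $(1+\tau(G))^{O(1)}$ integer roots.

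\begin{lemma}\label{lemma:factor}
Let $k$ be sufficiently large, and let $M$ be a nonzero integer divisible by every prime $p\leq2^k$. Then $\Phi(k)=O(\tau(M)^3)$.
\end{lemma}
\begin{proof}
Write $\tau=\tau(M)$, and let $\rho_j$ be the fraction of the primes $p\leq2^j$ that divide $M$. Then $\rho_j=1$ for $1\leq j\leq k$. Since $M$ has at most $2^\tau$ prime divisors, $\rho_j\leq3/4$ for some $j=O(\tau)$. Take the least such $j$, so that $j>k$. By the prime number theorem, there are at most three times as many primes up to $2^j$ as up to $2^{j-1}$. Hence $\rho_j\geq\rho_{j-1}/3>1/4$.

Let $p,q\leq2^j$ be independent random primes and let $N=pq$. Exactly one of $p,q$ divides $M$ with probability $2\rho_j(1-\rho_j)\geq3/8$, and in that case $\gcd(M,N)$ is a prime factor of $N$. We obtain $M$ modulo $N$ by running the program for $M$ modulo $N$. Together with the greatest common divisor, this takes a Boolean circuit of size $O(\tau j^2+j^3)=O(\tau^3)$.
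\end{proof}

The next lemma is the usual second moment bound for linear hashing.

\begin{lemma}\label{lemma:hash}
Let $F$ be a finite field and let $Y\subseteq F^n$ be nonempty. If $(\lambda,b)$ is uniform in $F^n\times F$, then with probability at least $1-|F|/|Y|$ there is $y\in Y$ with $b=\sum_i\lambda_iy_i$.
\end{lemma}
\begin{proof}
For $y\neq y'$, the linear forms $b-\sum_i\lambda_iy_i$ and $b-\sum_i\lambda_iy'_i$ in $(\lambda,b)$ are linearly independent. So the $|Y|$ events are pairwise independent, and each has probability $1/|F|$. Chebyshev's inequality gives the claim.
\end{proof}

\subsection{Remarks on notation}
We write $[R]=\{1,\dots,R\}$. Two elementary facts are used repeatedly. A nonzero complex polynomial of degree $D$ vanishes at a uniformly random point of $[R]^n$ with probability at most $D/R$. The residue modulo $p$ of a uniformly random element of $[R]$ is within total variation distance $p/R$ of the uniform distribution.

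Symmetric cones are given in standard coordinates. Thus each simple factor is a half-line, a Lorentz cone, or a cone of positive semidefinite Hermitian matrices over the reals, the complex numbers, the quaternions or the octonions \cite{FK94}. We identify the three-dimensional Lorentz cone with $\PSD{2}$ through
\[
(x_0,x_1,x_2)\mapsto\begin{pmatrix}x_0+x_1&x_2\\x_2&x_0-x_1\end{pmatrix}.
\]
Implicit constants may depend on $\mathcal{C}$ and, in the general case, on the cone $\cK_0$.

\section{Boundary considerations}\label{sec:bd}
We first show that an algorithm must compute an equation for the boundary between its two answers.

\begin{lemma}\label{lemma:bd}
Let $\cY,\cN\subseteq\RR^N$ be disjoint open sets. Suppose that an algorithm of cost $T\geq1$ answers ``yes'' on the rational points of $\cY$ and ``no'' on the rational points of $\cN$. Let $\Omega\subseteq\RR^q$ be a nonempty connected open set, and let $\psi:\Omega\to\RR^N$ be a real analytic map such that
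\begin{enumerate}[label=({\it\roman*})]
\item $\psi(\Omega)$ lies in the closure of $\cY$ and in the closure of $\cN$,
\item $\psi$ maps rational points to points with algebraic coordinates.
\end{enumerate}
Then there is a nonzero $G\in\ZZ[x_1,\dots,x_N]$ with $G\circ\psi=0$ and $\tau(G)=O(T^2)$.
\end{lemma}
\begin{proof}
\emph{The constants.} Let $t^0$ be a transcendence basis of the field $\QQ(\mathcal{C})$. We can write $\QQ(\mathcal{C})=\QQ(t^0)(\alpha)$, where the minimal polynomial of $\alpha$ is monic with coefficients in $\ZZ[t^0]$. Every machine constant is a quotient of two elements of the ring $\Lambda=\ZZ[t^0][\alpha]$.

Along a path of a tree, regard the inputs $x$ and the oracle replies $w$ as variables. Represent each computed number by a numerator and a denominator in $\Lambda[x,w]$, using the school rules for fractions. Each of these polynomials is obtained from $x$, $w$, $t^0$ and $\alpha$ by $O(T)$ ring operations.

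\emph{A generic run.} There are countably many $Q\in\Lambda[x]$. If $Q\circ\psi$ is not identically zero, its zero set has measure zero in $\Omega$. So there is a point $x^0\in\psi(\Omega)$ with the property
\begin{equation}\label{eq:generic}
Q\in\Lambda[x],\quad Q(x^0)=0\quad\Longrightarrow\quad Q\circ\psi=0.
\end{equation}
Run every tree on $x^0$. The admissible replies to an oracle call form a nonempty open set. We can therefore choose the replies $w^0$ one after the other so that their coordinates are algebraically independent over $\QQ(\mathcal{C},x^0)$. Divisors are tested before use, so no denominator vanishes at $(x^0,w^0)$.

We claim that in one of these runs a test has a numerator $P$ that vanishes at $(x^0,w^0)$ but is not the zero polynomial. Suppose not. Keep $w^0$ fixed and move $x$ slightly away from $x^0$. The tests with a nonzero value keep their signs, and the tests with value zero remain zero. The replies $w^0$ remain admissible because the oracles are open sets. There are finitely many trees, so the algorithm can give the same answer on a whole neighborhood of $x^0$. By $(i)$, that neighborhood contains rational points of both $\cY$ and $\cN$. This contradiction proves the claim.

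By the choice of $w^0$, every coefficient of $P$, viewed as a polynomial in $w$, vanishes at $x^0$. By \eqref{eq:generic}, $P(\psi(v),w)=0$ for all $v\in\Omega$ and all $w$.

\emph{Removing the constants.} The ring $\Lambda$ is a free module of fixed rank over $\ZZ[t^0]$, and $\ZZ[t^0]$ is a polynomial ring $\ZZ[t]$. Let $H\in\ZZ[x,w,t]$ be the norm of $P$, that is, the determinant of multiplication by $P$. Working with coordinates in a basis of $\Lambda$ gives $\tau(H)=O(T)$. The polynomial $H(x,w,t^0)$ is the product of the conjugates of $P$ over $\QQ(t^0)$. Hence it is nonzero and divisible by $P$, and $H(\psi(v),w,t^0)=0$ for all $v$ and $w$.

If $v$ is rational, then $\psi(v)$ is algebraic by $(ii)$. Since $t^0$ is algebraically independent over $\overline{\QQ}$, the polynomial $H(\psi(v),w,t)$ vanishes identically in $(w,t)$. By continuity this holds for every $v\in\Omega$.

Finally, $H$ has degree $2^{O(T)}$ and involves $O(T)$ of the variables $w,t$. We can substitute integers of $O(T)$ bits for these variables so that the result $G(x)$ is nonzero. Producing the integers takes $O(T^2)$ operations.
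\end{proof}

We apply the lemma first to symmetric cones, where everything is explicit, and then to arbitrary cones.

\subsection{The simple case}\label{sec:simple}
For $a\in\RR^n$ with positive entries and $b\in\RR$, consider the system
\begin{equation}\label{eq:family}
\begin{pmatrix}s&y_i\\y_i&a_is\end{pmatrix}\succ0\quad(i=1,\dots,n),\qquad y_1+\dots+y_n=bs
\end{equation}
in the unknowns $s,y_1,\dots,y_n$. Any solution has $s>0$, and the matrix inequalities then say that $|y_i|<s\sqrt{a_i}$. So \eqref{eq:family} is feasible if and only if $|b|<\sum_i\sqrt{a_i}$. It is an instance of \eqref{eq:P} over $(\PSD{2})^n$, and the entries of $\cA$ are affine functions of $(a,b)$ with bounded integer coefficients. We put
\begin{equation}\label{eq:sets}
\begin{gathered}
\cY=\Big\{(a,b): a>0,\ |b|<\sum_i\sqrt{a_i}\Big\},\quad
\cN=\Big\{(a,b): a>0,\ b>\sum_i\sqrt{a_i}\Big\},\\
\psi(u)=(u_1^2,\dots,u_n^2,u_1+\dots+u_n)\quad\text{for }u>0.
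\end{gathered}
\end{equation}
These data satisfy conditions $(i)$ and $(ii)$ of Lemma~\ref{lemma:bd}.

\begin{proposition}\label{prop:simple}
Let $G\in\ZZ[a,b]$ be nonzero with $G\circ\psi=0$, and let $\sigma\geq\max\{\tau(G),n\}$ be an integer. Then:
\begin{enumerate}[label=({\it\roman*})]
\item there is a nonzero $g\in\ZZ[b]$ with at least $2^n$ integer roots and $\tau(g)=O(n\sigma)$,
\item there is a nonzero integer $M$ with $\tau(M)=O(n^2\sigma)$ that is divisible by every prime $p\leq2^{n-2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $H(u,b)=G(u_1^2,\dots,u_n^2,b)$. It is a nonzero polynomial of degree at most $2^{\sigma+1}$. The identity $H(u,\sum_iu_i)=0$ holds on an open set, so it is a polynomial identity. Since $H$ is even in each $u_i$, we obtain
\begin{equation}\label{eq:sheets}
H\Big(u,\sum_iy_iu_i\Big)=0\quad\text{in }\ZZ[u],\quad\text{for every }y\in\{-1,1\}^n.
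\end{equation}
Let $R=2^{3\sigma+4}$.

$(i)$ Take a nonzero coefficient of $H$, viewed as a polynomial in $b$. Multiply it by all the nonzero linear forms in $u$ with coefficients in $\{-1,0,1\}$. The product has degree at most $2^{\sigma+1}+3^n<R$, so it is nonzero at some $u\in[R]^n$. For this $u$, the polynomial $g=H(u,\cdot)$ is nonzero and the $2^n$ roots given by \eqref{eq:sheets} are distinct. Computing $u$ takes $O(n\sigma)$ operations.

$(ii)$ Draw $(u,b)$ uniformly from $[R]^{n+1}$, and let $p\leq2^{n-2}$ be an odd prime. By \eqref{eq:sheets}, $p$ divides $H(u,b)$ whenever $b\equiv\sum_iy_iu_i\pmod p$ for some $y\in\{-1,1\}^n$. By Lemma~\ref{lemma:hash}, this happens with probability at least
\[
1-\frac{p}{2^n}-\frac{(n+1)p}{R}\geq\frac12.
\]
Let $M$ be twice the product of $n$ independent copies of $H(u,b)$. The probability that some prime $p\leq2^{n-2}$ does not divide $M$ is at most $2^{n-2}2^{-n}=1/4$. The probability that $M=0$ is at most $n2^{\sigma+1}/R\leq1/4$. So some outcome has both required properties. Each copy costs $O(n\sigma)$ operations.
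\end{proof}

\subsection{The general case}\label{sec:general}
Now let $\cK_0\subseteq\RR^d$ be a regular cone that is not polyhedral and is semialgebraic over $\QQ$. The latter means that it is a Boolean combination of sets defined by polynomial inequalities with rational coefficients. Choose a rational linear form $s$ that is positive on $\cK_0\setminus\{0\}$. The base $B=\{z\in\cK_0: s(z)=1\}$ is a convex body in the affine space $\{s=1\}$. It is not a polytope, so its dimension is at least $2$. The following lemma supplies a replacement for the square root.

\begin{lemma}\label{lemma:arc}
There are linearly independent rational vectors $e,u,v$ with $s(e)=1$ and $s(u)=s(v)=0$, a nonempty open interval $I$, and continuous functions $\theta_-<\theta$ on $I$ with the following properties.
\begin{enumerate}[label=({\it\roman*})]
\item For $x\in I$, we have $e+xu+yv\in\interior\cK_0$ if and only if $\theta_-(x)<y<\theta(x)$.
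\item The function $\theta$ is analytic and satisfies $\varphi(x,\theta(x))=0$. Here $\varphi\in\overline{\QQ}[x,y]$ is irreducible over $\CC$, and it is monic in $y$ of degree $\delta\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work inside $\{s=1\}$. The boundary of $B$ is semialgebraic over $\QQ$ and has empty interior, so a nonzero rational polynomial vanishes on it. Split this polynomial into irreducible factors over $\CC$, which may be taken to have algebraic coefficients. The real zeros of the linear factors lie in finitely many hyperplanes. These hyperplanes do not cover the boundary of $B$. Otherwise $B$ would be the closure of a union of cells of their arrangement, and hence a polytope. Let $z_0$ be a boundary point that lies on none of them.

By Bertini's theorem \cite{Jo83}, a polynomial in at least two variables that is irreducible over $\CC$ remains irreducible on a general affine plane. So, for $(e,u,v)$ in a nonempty Zariski open set, the three vectors are independent and each nonlinear factor $f$ gives an irreducible polynomial $f(e+xu+yv)$ whose degree in $y$ equals $\deg f$. Choose a rational triple in this set such that $e$ is interior to $B$ and the ray $e+\RR_+v$ leaves $B$ close to $z_0$.

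For $x$ near $0$, let $\theta_-(x)<\theta(x)$ be the two values of $y$ at which the line $e+xu+yv$ meets the boundary of $B$. By convexity they are continuous and satisfy $(i)$. The point $e+xu+\theta(x)v$ is close to $z_0$, so some nonlinear factor vanishes there. Finitely many closed sets that cover an interval cannot all have empty interior. Hence a single factor vanishes at these points for all $x$ in some open interval. Let $\varphi$ be its restriction to the plane, divided by the coefficient of the highest power of $y$, which is a constant.

The discriminant $\Delta(x)$ of $\varphi$ with respect to $y$ is nonzero because $\varphi$ is irreducible. Let $I$ be a subinterval without zeros of $\Delta$. The implicit function theorem shows that $\theta$ is analytic on $I$.
\end{proof}

For $a\in I^n$, $\lambda\in\RR^n$ with positive entries and $b\in\RR$, consider the system
\begin{equation}\label{eq:family2}
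s_0(e+a_iu)+y_iv\in\interior\cK_0\quad(i=1,\dots,n),\qquad\sum_i\lambda_iy_i=bs_0
\end{equation}
in the unknowns $s_0,y_1,\dots,y_n$. Complete $e,u,v$ to a rational basis and use the dual basis. Then \eqref{eq:family2} becomes an instance of \eqref{eq:P} over $\cK_0^n$, and the entries of $\cA$ are affine functions of $(a,\lambda,b)$ with coefficients from a fixed finite set of rationals. Applying the form $s$ shows that $s_0>0$ in any solution. So the system is feasible if and only if
\[
\sum_i\lambda_i\theta_-(a_i)<b<\sum_i\lambda_i\theta(a_i).
\]
Let $\cY$ be this set of parameters, and let $\cN$ be the set where $b>\sum_i\lambda_i\theta(a_i)$. Put
\begin{equation}\label{eq:psi2}
\psi(a,\lambda)=\Big(a,\lambda,\sum_i\lambda_i\theta(a_i)\Big)\quad\text{for }a\in I^n,\ \lambda>0.
\end{equation}
Conditions $(i)$ and $(ii)$ of Lemma~\ref{lemma:bd} hold again.

The curve $\varphi=0$ may have few rational points, so the proof of Proposition~\ref{prop:simple} does not apply directly. We will work in a finite field large enough to contain all the branches.

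\begin{proposition}\label{prop:general}
There is $c>0$, depending only on $\cK_0$, such that the following holds for all large $n$. Let $G\in\ZZ[a,\lambda,b]$ be nonzero with $G\circ\psi=0$ for the map \eqref{eq:psi2}, and let $\sigma\geq\max\{\tau(G),n\}$. Then there is a nonzero integer $M$ with $\tau(M)=O(n^2\sigma)$ that is divisible by every prime $p\leq2^{cn}$.
\end{proposition}
\begin{proof}
A polynomial that vanishes at infinitely many points of an irreducible plane curve vanishes on the whole curve. Applying this to the pairs $(a_i,y_i)$ one at a time gives
\begin{equation}\label{eq:sheets2}
G\Big(a,\lambda,\sum_i\lambda_iy_i\Big)=0\quad\text{for all }a,\lambda,y\in\CC^n\text{ with }\varphi(a_i,y_i)=0\text{ for every }i.
\end{equation}

Let $L$ be a number field containing the coefficients of $\varphi$, and put $E=(\delta[L:\QQ])!$. Let $D$ be a positive integer such that the coefficients of $D\varphi$ are algebraic integers. Let $\mathcal{O}$ be the ring of algebraic numbers that are integral over $\ZZ[1/D]$. For each prime $p\nmid D$, fix a ring homomorphism $\pi:\mathcal{O}\to\overline{\FF}_p$. There is a constant $p_0\geq D$ such that, for every $p>p_0$, the polynomial $\pi(\Delta)$ is nonzero and has at most $p/4$ roots.

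For an integer $a_i$, the roots of $\varphi(a_i,\cdot)$ belong to $\mathcal{O}$. Their images under $\pi$ are the roots of the reduced polynomial. They have degree at most $\delta[L:\QQ]$ over $\FF_p$, so they lie in $F=\FF_{p^E}$. They are distinct if $\pi(\Delta(a_i))\neq0$.

\emph{A random integer.} Let $R$ be an integer to be fixed below. Draw the following independently and uniformly from $[R]$:
\begin{itemize}
\item the integers $a_1,\dots,a_n$,
\item the lower coefficients of a monic polynomial $f(\xi)$ of degree $E$,
\item the coefficients of polynomials $\lambda_1(\xi),\dots,\lambda_n(\xi),b(\xi)$ of degree less than $E$.
\end{itemize}
There are at most $4nE$ random integers in all. Let $\omega_1,\dots,\omega_E\in\mathcal{O}$ be the roots of $f$, listed with multiplicity, and put
\[
m=\prod_{j=1}^EG(a,\lambda(\omega_j),b(\omega_j)).
\]
This is the determinant of multiplication by $G(a,\lambda(\xi),b(\xi))$ in the ring $\ZZ[\xi]/(f)$. Hence $m$ is an integer. Since $E$ is a constant, $\tau(m)=O(\sigma+n\log R)$.

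Fix $f$ and the nonconstant coefficients of $\lambda$ and $b$. Each factor of $m$ is then a nonzero polynomial of degree at most $2^\sigma$ in the remaining random integers. So $m=0$ with probability at most $E2^\sigma/R$.

\emph{Divisibility.} Let $p_0<p\leq2^{n/(2E)-1}$, and suppose first that all the random integers are exactly uniform modulo $p$. With probability at least $1/(2E)$, the polynomial $f$ is irreducible modulo $p$. Independently, by Markov's inequality, with probability at least $1/2$ we have $\pi(\Delta(a_i))\neq0$ for at least $n/2$ indices $i$.

Condition on $f$ and $a$, and assume that both events occur. Fix a root $\bar\omega\in F$ of the reduction of $f$. It equals $\pi(\omega_j)$ for some $j$. The elements $1,\bar\omega,\dots,\bar\omega^{E-1}$ form a basis of $F$, so $(\lambda(\bar\omega),b(\bar\omega))$ is uniform in $F^{n+1}$. The set
\[
Y=\{(\pi(y_1),\dots,\pi(y_n)):\varphi(a_i,y_i)=0\text{ for every }i\}\subseteq F^n
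\]
has at least $2^{n/2}\geq2|F|$ elements. By Lemma~\ref{lemma:hash}, with probability at least $1/2$ there are roots $y_1,\dots,y_n$ such that
\[
\pi(b(\omega_j))=\pi\Big(\sum_i\lambda_i(\omega_j)y_i\Big).
\]
In that case \eqref{eq:sheets2} gives $\pi(G(a,\lambda(\omega_j),b(\omega_j)))=0$, so $p$ divides $m$.

The event just described depends only on the residues modulo $p$, and it has probability at least $1/(8E)$ when they are uniform. If $R\geq64nE^22^n$, the true probability is at least $1/(8E)-4nEp/R\geq1/(16E)$.

\emph{Amplification.} Take $R=64nE^22^{\lceil\sigma\rceil}$, and let $M$ be $p_0!$ times the product of $16En$ independent copies of $m$. Then $M=0$ with probability at most $1/4$. A given prime $p\leq2^{n/(2E)-1}$ fails to divide $M$ with probability at most $\exp(-n)$. A union bound shows that some outcome is nonzero and divisible by all these primes. Since $\log R=O(\sigma)$, we have $\tau(M)=O(n^2\sigma)$. For large $n$ we may take $c=1/(4E)$.
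\end{proof}

\section{The lower bound}\label{sec:full}
We can now combine the pieces. An algorithm \emph{decides \eqref{eq:P} over $\cK$} if it is correct for every rational matrix $\cA$ with at most $\dim\cK$ rows.

\begin{theorem}\label{theo:main}
Let $n$ be sufficiently large.
\begin{enumerate}[label=({\it\roman*})]
\item Let $\cK$ be a symmetric cone whose simple factors have ranks $r_1,\dots,r_\ell$, and suppose that $n=\sum_i\lfloor r_i/2\rfloor$. If an algorithm of cost $T$ decides \eqref{eq:P} over $\cK$, then
\[
\Phi(n-2)=O\big((T+n)^{12}\big).
\]
Moreover, there is a nonzero $g\in\ZZ[b]$ with at least $2^n$ integer roots and $\tau(g)=O((T+n)^3)$.
\item Let $\cK_0$ be a non-polyhedral regular cone that is semialgebraic over $\QQ$. There is $c>0$, depending only on $\cK_0$, such that if an algorithm of cost $T$ decides \eqref{eq:P} over $\cK_0^n$, then
\[
\Phi(\lfloor cn\rfloor)=O\big((T+n)^{12}\big).
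\]
\end{enumerate}
\end{theorem}
\begin{proof}
$(i)$ We first embed \eqref{eq:family} in $\cK$. In a Lorentz factor, set all but the first three coordinates to zero. In a matrix factor of rank $r_i$, keep only the real block diagonal matrices with $\lfloor r_i/2\rfloor$ blocks of order two, followed by one block of order one if $r_i$ is odd. Require all blocks of order one, including the half-line factors, to equal the unknown $s$ of \eqref{eq:family}. Impose \eqref{eq:family} on the $n$ blocks of order two.

The resulting instance is feasible if and only if \eqref{eq:family} is. Each entry of its matrix can be computed from $(a,b)$ in $O(1)$ operations at the moment it is read. So we have an algorithm of cost $O(T)$ that separates the rational points of the sets in \eqref{eq:sets}. Lemma~\ref{lemma:bd} gives a polynomial $G$ to which Proposition~\ref{prop:simple} applies with $\sigma=O((T+n)^2)$. That proposition gives $g$, and an integer $M$ with $\tau(M)=O((T+n)^4)$. Lemma~\ref{lemma:factor} then bounds $\Phi(n-2)$.

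$(ii)$ Argue in the same way with \eqref{eq:family2} and Proposition~\ref{prop:general}.
\end{proof}

In item $(i)$ we have $n\geq(r-\ell)/2$, where $r=\sum_ir_i$ is the rank of $\cK$. The difference $r-\ell$ is zero exactly when $\cK$ is an orthant.

\begin{corollary}\label{cor:main}
Assume the factoring hypothesis.
\begin{enumerate}[label=({\it\roman*})]
\item No algorithm of cost polynomial in $n$ decides \eqref{eq:P} over $\PSD{n}$, over a product of $n$ Lorentz cones of dimension at least three, or over $\cK_0^n$ for a cone $\cK_0$ as in Theorem~\ref{theo:main}.
\item If $\Phi(k)\geq2^{k^\gamma}$ for some $\gamma>0$ and all large $k$, then the cost in each of these cases is at least $2^{\Omega(n^\gamma)}$.
\item Problem \eqref{eq:P} over $\PSD{n}$ belongs to $\mathrm{N P}_\RR\cap\mathrm{coNP}_\RR$ but not to $\mathrm{P}_\RR$. Neither it nor its complement belongs to the class of digital nondeterminism \cite{CM96}.
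\end{enumerate}
For $\PSD{n}$ and for Lorentz cones, items $(i)$ and $(iii)$ also hold if the $\tau$-conjecture is assumed instead.
\end{corollary}
\begin{proof}
The lower bounds follow from Theorem~\ref{theo:main}, since Definition~\ref{def:alg} includes machines that guess bits. For the upper bounds in $(iii)$, a solution certifies feasibility. By the Gordan--Stiemke alternative, a nonzero positive semidefinite matrix in the range of $\cA^\top$ certifies infeasibility. Both certificates can be checked by Gaussian elimination.
\end{proof}

If $\cK_0$ is a rational polyhedral cone, then \eqref{eq:P} over $\cK_0^n$ is a linear program. For rational data it can be decided with polynomially many operations \cite{SP26}. So, under the factoring hypothesis, the half-line is the only simple symmetric cone whose powers admit such an algorithm.

\section{Two complements}\label{sec:more}

\subsection{The dependence on $\epsilon$}
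Some methods, such as the one in \cite{PS17}, are not given a tolerance. They run until they find a solution, and their cost depends on how well conditioned the instance is. The next result bounds this dependence from below.

\begin{theorem}\label{theo:eps}
Let $\cK=(\PSD{2})^n$ with $n$ large, and let $0<\epsilon<1/4$. Consider a single computation tree with input $\cA$, constants $\{0,1\}$ and no oracles. Suppose that on rational inputs it never reports that an infeasible instance is feasible. Suppose also that it reports feasibility within $T$ steps whenever there is an $\epsilon$-feasible solution. Then
\[
T+n=\Omega\Big(\min\big\{\log\log(1/\epsilon),\ \Phi(n-2)^{1/9}\big\}\Big).
\]
\end{theorem}
\begin{proof}
Put $S=T+n$, and restrict the tree to the instances \eqref{eq:family}. Let $\mathcal{P}\subset\ZZ[a,b]$ consist of the nonzero numerators and denominators of the numbers tested in the first $T$ steps, over all paths. There are $2^{O(S)}$ of them, and each $P\in\mathcal{P}$ has $\tau(P)=O(S)$.

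Suppose that $P\circ\psi=0$ for some $P\in\mathcal{P}$, where $\psi$ is as in \eqref{eq:sets}. Then Proposition~\ref{prop:simple} with $\sigma=O(S)$ and Lemma~\ref{lemma:factor} give $\Phi(n-2)=O(S^9)$, and we are done.

Otherwise the product of all the $P\circ\psi$ is a nonzero polynomial of degree $2^{O(S)}$. It is nonzero at some $u\in[R]^n$ with $R=2^{O(S)}$. Write $\psi(u)=(a,b_0)$. This is an integer point, so $|P(a,b_0)|\geq1$ for every $P\in\mathcal{P}$. The bounds on degrees and coefficients give
\[
\Big|\frac{\partial P}{\partial b}(a,b)\Big|\leq2^{2^{O(S)}}\quad\text{for }|b-b_0|\leq1.
\]
Hence there is a rational $\eta\in(0,1)$ with $1/\eta\leq2^{2^{O(S)}}$ such that no $P\in\mathcal{P}$ vanishes on $\{a\}\times[b_0-\eta,b_0+\eta]$.

The instances $(a,b_0-\eta)$ and $(a,b_0+\eta)$ therefore follow the same path for $T$ steps. The second one is infeasible, so the first one is not reported feasible within $T$ steps. It follows that the first one has no $\epsilon$-feasible solution. It does, however, have the solution
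\[
s=\frac1{1+R^2},\qquad y_i=s\Big(u_i-\frac\eta n\Big).
\]
Each block of this solution has trace at most $1$ and determinant at least $s^2\eta/n$. So all its eigenvalues are at least $s^2\eta/n$. We conclude that $\epsilon>s^2\eta/n$, which gives $\log\log(1/\epsilon)=O(S)$.
\end{proof}

In particular, the factoring hypothesis excludes for such trees every bound of the form $n^{B}(\log\log(1/\epsilon))^{1-\gamma}$ with $\gamma>0$. To see this, take $\log\log(1/\epsilon)=n^A$ with $A>\max\{1,B/\gamma\}$.

\subsection{Convex quadratic constraints and the resultant}
The boundary in Section~\ref{sec:simple} has a closed form. Second order cone feasibility also contains a much less special boundary, namely the hypersurface of solvable overdetermined quadratic systems.

\begin{theorem}\label{theo:res}
Suppose that an algorithm of cost $T$ decides \eqref{eq:P} over $(\PSD{2})^{(m+1)^2}$. Then there is a nonzero integer polynomial $G$ in the coefficients of $m+1$ quadratic polynomials in $m$ variables such that $\tau(G)\leq(T+m)^{O(1)}$ and, over every field, $G$ vanishes at each system that has a common zero.
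\end{theorem}
\begin{proof}
Let $q_0,\dots,q_m$ be quadratic polynomials on $\RR^m$ with positive definite Hessians. Symmetric Gaussian elimination writes
\[
q_j(z)=\sum_{k=1}^md_{jk}\,l_{jk}(z)^2+g_j^\top z+h_j,
\]
with $d_{jk}>0$ and linear forms $l_{jk}$. There is $z$ with $q_j(z)<0$ for all $j$ if and only if the system
\[
\begin{pmatrix}s&l_{jk}(z)\\l_{jk}(z)&w_{jk}\end{pmatrix}\succ0,\qquad
\begin{pmatrix}s&0\\0&-\sum_kd_{jk}w_{jk}-g_j^\top z-h_js\end{pmatrix}\succ0
\qquad(\text{all }j,k)
\]
has a solution $(s,z,w)$. These $(m+1)^2$ blocks range over a linear subspace, and a matrix with that kernel can be computed in $m^{O(1)}$ operations. So we have an algorithm of cost $T+m^{O(1)}$ for strict feasibility of such systems. Within the open set of systems with positive definite Hessians, let $\cY$ be the set of strictly feasible ones, and let $\cN$ be the interior of its complement.

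Let $\psi$ take a point $z^0$ and the nonconstant coefficients of $q_0,\dots,q_m$, and supply the constant terms that make every $q_j(z^0)$ zero. This is a polynomial map with integer coefficients. Choose $g_0,\dots,g_m$ to be the vertices of a simplex with $0$ in its interior. Let $\Omega$ be a small ball around the parameters $z^0=0$ and $q_j(z)=\|z\|^2+g_j^\top z$.

For parameters in $\Omega$, the Hessians are positive definite and there are $\mu_j>0$ with $\sum_j\mu_j\nabla q_j(z^0)=0$. By convexity, $\sum_j\mu_jq_j\geq0$ everywhere. Lowering all the constant terms slightly gives a point of $\cY$. Raising them makes $\sum_j\mu_jq_j$ a strongly convex function with positive minimum. This persists under small perturbations, so we get a point of $\cN$.

Lemma~\ref{lemma:bd} now gives $G$ with $G\circ\psi=0$. This is an identity between integer polynomials, so it holds over every field. Every system with a common zero is in the image of $\psi$.
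\end{proof}

The polynomial $G$ has degree at most $2^{\tau(G)}$, and each nonzero coefficient has at most $2^{\tau(G)}$ prime divisors. So for all but a negligible fraction of the primes $p\leq2^{3\tau(G)}$, it is nonzero modulo $p$ and $p>100\deg G$. For such $p$, evaluating $G$ proves the unsolvability of at least $99\%$ of all systems of $m+1$ quadratic equations in $m$ variables over $\FF_p$. It never errs on a solvable system. If $T$ were polynomial in $m$, this would distinguish random systems from systems with a planted solution by circuits of polynomial size.

\section{Final remarks}\label{sec:conc}
We have shown that, unless factoring is easy, no method based on rational operations, comparisons and approximate spectral computations decides \eqref{eq:P} over second order or semidefinite cones at a cost polynomial in the dimensions alone. Some dependence on a tolerance, such as the one in \cite{LKMT19}, is therefore unavoidable for these methods. Three things are not covered.

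First, nothing is claimed about the Turing model, or about operation counts that depend on the bit length of the data. The hard instances in Theorem~\ref{theo:eps} are rational, but one of their entries may have exponentially many bits in $T$. Polynomial solvability of semidefinite feasibility in the Turing model remains open.

Second, the oracles of Section~\ref{sec:model} must allow some error, however small. With $n$ \emph{exact} square roots, the family \eqref{eq:family} is trivial. Exact square roots are not part of the model in \cite{BSS89,Ra97}, but optimization algorithms, including the one in \cite{LKMT19}, are often written with them. Our bound applies to such an algorithm provided that it tolerates sufficiently small errors in those operations. We see no way to decide the family in Theorem~\ref{theo:res} with exact square roots or exact eigenvalues, but we have not proved a lower bound for machines that have them.

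Third, Theorem~\ref{theo:eps} gives only $\log\log(1/\epsilon)$, while the general algorithms pay $\log(1/\epsilon)$. Sums of square roots cannot close this gap, because Newton's iteration approximates them with quadratic convergence. It would be interesting to know whether a cost polynomial in the dimensions and in $\log\log(1/\epsilon)$ is possible for semidefinite feasibility.

\appendix
\section{The case of semidefinite programming}\label{app:sdp}
The lower bound does not depend on the homogeneous form of \eqref{eq:P}, on its strict inequality, or on degenerate instances.

\begin{corollary}
Under the factoring hypothesis, or under the $\tau$-conjecture, neither of the following problems has an algorithm of cost polynomial in the dimensions, even for rational data.
\begin{enumerate}[label=({\it\roman*})]
\item Given symmetric matrices $A_0,\dots,A_m$, decide whether $A_0+\sum_iy_iA_i\succeq0$ for some $y$.
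\item Given a semidefinite program in standard form whose primal and dual are both strictly feasible, and a number $b$ different from its optimal value, decide whether the optimal value exceeds $b$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $(i)$, take the block diagonal inequality
\[
\begin{pmatrix}1&y_i\\y_i&a_i\end{pmatrix}\succeq0\quad(i=1,\dots,n),\qquad y_1+\dots+y_n-b\geq0.
\]
For $a>0$ it is feasible if and only if $b\leq\sum_i\sqrt{a_i}$.

For $(ii)$, maximize $\sum_{i=1}^nX_{0i}$ over $X\in\PSD{n+1}$ subject to $X_{00}=1$ and $X_{ii}=a_i$. A diagonal matrix is strictly feasible for the primal. The dual is strictly feasible because the identity lies in the span of the constraint matrices. Every feasible $X$ has $X_{0i}\leq\sqrt{a_i}$, and equality holds for all $i$ at $X=zz^\top$ with $z=(1,\sqrt{a_1},\dots,\sqrt{a_n})$. So the optimal value is $\sum_i\sqrt{a_i}$.

In both cases, an algorithm for the problem separates the rational points of the sets in \eqref{eq:sets}. The claim follows from Lemma~\ref{lemma:bd}, Proposition~\ref{prop:simple} and Lemma~\ref{lemma:factor}.
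\end{proof}

\end{document}
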